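# Sharp return probabilities for the random walk driven by the planar Gaussian free field, at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Biskup, Ding and Goswami showed that the walk on $\mathbb Z^2$ with conductances $e^{\gamma(\eta_x+\eta_y)}$, where $\eta$ is the pinned Gaussian free field, has return probability $T^{-1}\exp\{O((\log T)^{1/2+\delta})\}$. For every $\gamma>0$ we determine this probability up to a tight factor. We deduce a central limit theorem and a law of the iterated logarithm for its logarithm. We also determine the displacement of the walk up to a tight factor, including logarithmic corrections at and above the critical point. The main step is to prove that crossing resistances are tight for every $\gamma$.

## 1. Introduction

Let $\eta$ be the centered Gaussian field on $\mathbb Z^2$ whose covariance is the Green function of simple random walk killed at $0$. Its law is $\mathbb P$. Fix $\gamma>0$ and give the edge $b=xy$ the conductance $e^{h_b}$, where $h_b=\gamma(\eta_x+\eta_y)$. Let $X$ be the discrete-time walk on this network, with quenched law $P^x_\eta$ and reversible measure $\pi_\eta(x)=\sum_{b\ni x}e^{h_b}$.

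Write $B(N)=[-N,N]^2\cap\mathbb Z^2$, and let $\tau_N$ be the exit time from $B(N)$. Let $\bar\eta_N$ be the average of $\eta$ under the exit distribution from $B(N)$ of *simple* random walk started at $0$.

Put $\theta=\gamma/\sqrt{\pi/2}$ and $\Theta(N)=N^{\psi}(1+\log_2N)^{-a}$, with $\psi$ and $a$ as in the table. Let $N_T$ be the least power of $2$ with $\Theta(N_T)\ge T$.

| | $\psi$ | $a$ | order of $N_T$ | $\sigma^2:=4\theta^2/\psi$ |
|---|---|---|---|---|
| $\theta<1$ | $2+2\theta^2$ | $0$ | $T^{1/\psi}$ | $2\theta^2/(1+\theta^2)$ |
| $\theta=1$ | $4$ | $1/2$ | $T^{1/4}(\log T)^{1/8}$ | $1$ |
| $\theta>1$ | $4\theta$ | $3\theta/2$ | $T^{1/\psi}(\log T)^{3/8}$ | $\theta$ |

### Previous results

Biskup, Ding and Goswami [BDG] proved recurrence. They also proved that, for all $\gamma,\delta>0$,
$$|\log (T P^0_\eta(X_{2T}=0))|\le(\log T)^{1/2+\delta}$$
with probability tending to one. With errors of the same kind they found the mean exit time, the effective resistances and a lower bound on $|X_T|$. Lee [Lee] obtained the exponents (spectral dimension $2$, walk dimension $\psi$) from general Einstein relations.

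Sharper results were known for small $\gamma$, in smoothed versions of the model. Ding and Wang [DW] proved tightness of crossing resistances, of exit times and of the rescaled walk. They suggested that tightness of resistances should hold for all $\gamma$. Armstrong, Bou-Rabee and Kuusi [ABK] constructed the scaling limit of the continuum diffusion at weak disorder.

### New results

All three theorems hold for **every** $\gamma>0$, in the original model of [BDG].

**Theorem 1 (return probability).** *For integers $T\ge2$ define $D_T$ by*
$$P^0_\eta(X_{2T}=0)=T^{-1}\exp\{-2\gamma\bar\eta_{N_T}+D_T\}.$$
*There are $c,C>0$, depending only on $\gamma$, such that $\mathbb P(|D_T|>s)\le Ce^{-cs^{1/3}}$ for all $T$ and all $s\ge0$.*

*Moreover, on an extension of the probability space there is a standard Brownian motion $W$ such that, almost surely,*
$$\log\big(TP^0_\eta(X_{2T}=0)\big)=W(\sigma^2\log T)+O\big((\log\log T)^3\big).$$
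*In particular,*
$$\frac{\log(TP^0_\eta(X_{2T}=0))}{\sqrt{\log T}}\Rightarrow\mathcal N(0,\sigma^2),\qquad \limsup_{T\to\infty}\frac{\pm\log(TP^0_\eta(X_{2T}=0))}{\sqrt{2\log T\,\log\log\log T}}=\sigma\quad\text{a.s.}$$

**Theorem 2 (displacement).** *For each $\varepsilon>0$ there is $A$ such that, for all large $T$, with $\mathbb P$-probability at least $1-\varepsilon$,*
$$P^0_\eta\Big(N_T/A\le|X_T|\le\max_{t\le T}|X_t|\le AN_T\Big)\ge1-\varepsilon.$$
*Also, the family $\log(E^0_\eta\tau_N/\Theta(N))$, $N\ge1$, is tight.*

**Theorem 3 (resistance).** *Let $R_N$ be either $R_{\rm eff}(B(N),B(2N)^c)$ or the resistance between the left and right sides of the network $B(N)$. Then*
$$\sup_{N\ge1}\mathbb E\big[(e^{2\gamma\bar\eta_N}R_N)^p\big]<\infty\qquad\text{for every }p\in\mathbb R.\tag{1.1}$$
*With the same $W$ as in Theorem 1, almost surely*
$$\log R_{\rm eff}(0,B(N)^c)=\max_{t\le4\theta^2\log N}W(t)+O(\log\log N).\tag{1.2}$$

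We do not prove that the tight quantities converge, or that the walk has a scaling limit.

### Method

Let $q$ be a high quantile of the logarithm of a crossing resistance. A hole-filling argument shows that the energy of a harmonic function spreads out after $e^{O(q)}$ dyadic scales. On a torus, hypercontractivity shows that the $j$-th scale contributes at most $C/j$ to the variance of the log-conductance. The variance is therefore $O(q)$. Duality and a Russo–Seymour–Welsh (RSW) estimate then give $q\le C\sqrt q$, which bounds $q$ without any small parameter.

The quantile bootstrap, the use of conformal maps for RSW, and the percolation bound on tails come from work on Liouville metrics [DF, DDDF]. Ding and Wang adapted them to resistances and combined them with energy decay. Perturbation by fields of small variance is used in [BDG]. Hypercontractive variance bounds are in the spirit of [BKS, BR, Ch]. Their use to close the bootstrap is what allows all $\gamma$.

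Constants $c,C$ may depend on $\gamma$ and on parameters declared fixed, but never on the scale. In Sections 2–4, $N=2^n$ unless stated otherwise. We put
$$\beta=2\theta,\qquad B_n=B(2^n),\qquad S_n=2\gamma\bar\eta_{2^n},\qquad V_n=\pi_\eta(B_n),\qquad\Theta_n=\Theta(2^n).$$
Note that $4\le\Theta_{n+1}/\Theta_n\le2^\psi$. An edge is identified with its midpoint, and hence with its dual edge.

## 2. Extremal length and Gaussian comparison

### 2.1 Extremal length

Let $I$ be a finite set, $g\in\mathbb R^I$, and $\Gamma$ a nonempty family of nonempty subsets of $I$. For $\rho:I\to[0,\infty)$ put $\ell_\rho(\Gamma)=\min_{P\in\Gamma}\sum_{b\in P}\rho_b$. Define
$$\mathcal L_g(\Gamma)=\max_{\rho\ne0}\frac{\ell_\rho(\Gamma)^2}{\sum_be^{g_b}\rho_b^2}=\min_\nu\sum_be^{-g_b}\,\nu\{P:b\in P\}^2,\tag{2.1}$$
where $\nu$ ranges over probability measures on $\Gamma$. The two expressions agree by the minimax theorem and Cauchy–Schwarz. Only the coordinates used by $\Gamma$ matter, and $\mathcal L_{g+g'}\le e^{-\min g'}\mathcal L_g$. We use two standard rules.

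* **Series.** If $P_1\cup\dots\cup P_m$ contains a member of $\Gamma$ whenever $P_i\in\Gamma_i$, then $\mathcal L_g(\Gamma)^{1/2}\le\sum_i\mathcal L_g(\Gamma_i)^{1/2}$. Indeed, $\ell_\rho(\Gamma)\le\sum_i\ell_\rho(\Gamma_i)$.
* **Parallel.** If each member of $\Gamma$ contains a member of some $\Gamma_i$, then $\mathcal L_g(\Gamma)^{-1}\le\sum_i\mathcal L_g(\Gamma_i)^{-1}$. Indeed, take optimizers with $\ell_{\rho_i}(\Gamma_i)=1$ and use $\rho=\max_i\rho_i$.

### 2.2 Comparison of fields

For a symmetric kernel $D$ on $I$, let $\|D\|_*$ be the infimum of $\max_i|\mathbf u_i|\max_j|\mathbf v_j|$ over Hilbert space representations $D(i,j)=\langle\mathbf u_i,\mathbf v_j\rangle$. This is the Schur multiplier norm. It dominates $\max|D|$ and does not increase when indices are repeated. We need two bounds on it.

**(a)** $\|D\|_*^2\le\max_i\sum_jD(i,j)^2$. To see this, take $\mathbf u_i=D(i,\cdot)$ and $\mathbf v_j=\delta_j$.

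**(b)** If $H$ is smooth near $K\times K$, with $K\subset\mathbb R^2$ compact, then $\|H(z_i,z_j)\|_*\le C(H,K)$ for any points $z_i\in K$. To see this, multiply $H$ by a smooth cutoff. Fourier inversion then gives a representation in $L^2(|\hat H|)$.

**Lemma 2.1.** *Let $g,g'$ be centered Gaussian vectors with $\|\operatorname{Cov}g-\operatorname{Cov}g'\|_*<A$. They can be coupled so that*
$$\mathbb E[(\mathcal L_{g'}(\Gamma)/\mathcal L_g(\Gamma))^p]\le C(A,p)\qquad\text{for all }\Gamma\text{ and }p\ge1.$$

*Proof.* Represent the difference $D$ of the covariances with $|\mathbf u_i|^2,|\mathbf v_i|^2\le A$. By symmetry,
$$D(i,j)=\tfrac14\langle\mathbf u_i+\mathbf v_i,\mathbf u_j+\mathbf v_j\rangle-\tfrac14\langle\mathbf u_i-\mathbf v_i,\mathbf u_j-\mathbf v_j\rangle.$$
Hence there is a coupling with $g+G=g'+G'$, where $G$ is independent of $g$, $G'$ is independent of $g'$, and $G,G'$ are centered Gaussian with variances at most $A$.

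Use the optimizers for $g$ in (2.1) as trial elements for $g+G$. This gives probability vectors $w,w'$, depending only on $g$, such that
$$\mathcal L_{g+G}/\mathcal L_g\le\sum_bw_be^{-G_b},\qquad\mathcal L_g/\mathcal L_{g+G}\le\sum_bw'_be^{G_b}.$$
By Jensen's inequality both ratios have $p$-th moment at most $e^{Ap^2/2}$. The same holds for $g',G'$. Conclude by Cauchy–Schwarz. ∎

### 2.3 A reference field

Fix a smooth, radial, nonnegative, positive definite function $\kappa$ supported in the open unit disc, with $\kappa(0)=1$. Let $\xi_1,\xi_2,\dots$ be independent smooth centered Gaussian fields on $\mathbb R^2$ with
$$\mathbb E\,\xi_k(x)\xi_k(y)=\beta^2\int_{2^{k-1}}^{2^k}\kappa\Big(\frac{x-y}s\Big)\frac{ds}s .$$
Put $\phi_n=\xi_1+\dots+\xi_n$ and $\phi_0=0$, and let $K_n$ be the covariance of $\phi_n$. The law of $\xi_k(2^k\cdot)$ does not depend on $k$. The field $\phi_n$ is stationary, isotropic and positively correlated, with range of dependence $N$.

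By scaling, $\int_0^\infty(\kappa(z/s)-1_{s>1})\,ds/s=\text{const}-\log|z|$. Therefore
$$K_n(x,y)=\beta^2\log\frac N{|x-y|\vee1}+J\Big(\frac{x-y}N\Big)+O(1_{|x-y|<1}),\tag{2.2}$$
where $J(z)=\text{const}+\beta^2\int_1^\infty(1-\kappa(z/s))\,ds/s$ is smooth.

A union bound over squares of side $2^{n-i}$ gives $\mathbb E\sup_{[0,3N]^2}|\xi_{n-i}|\le C\sqrt{i+1}$. Gaussian concentration then gives, for $j\ge1$, $0\le n-k\le j$ and $s\ge0$,
$$\mathbb P\Big(\sup_{[0,3N]^2}|\phi_n-\phi_k|>Cj^{3/2}+s\Big)\le e^{-cs^2/j}.\tag{2.3}$$

**Lemma 2.2.** *Fix $A$, a compact set $K$, and a map $f$ that is injective and holomorphic near $K$. Let $x_i\in NK$ be edge midpoints, possibly repeated, and let $|y_i-Nf(x_i/N)|\le A$. Then $\|K_n(y_i,y_j)-K_n(x_i,x_j)\|_*\le C$.*

*Proof.* Put $x_i'=Nf(x_i/N)$. Then
$$K_n(y_i,y_j)-K_n(x_i',x_j')=\sum_{k\le n}\mathbb E\big[(\xi_k(y_i)-\xi_k(x_i'))\xi_k(y_j)+\xi_k(x_i')(\xi_k(y_j)-\xi_k(x_j'))\big].$$
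The $k$-th term has norm at most $C2^{-k}$.

The map $f$ is bi-Lipschitz on $K$. So by (2.2), $K_n(x_i',x_j')-K_n(x_i,x_j)$ equals $H(x_i/N,x_j/N)$ plus a bounded kernel supported on $|x_i-x_j|\le C$, where
$$H(z,w)=-\beta^2\log\Big|\frac{f(z)-f(w)}{z-w}\Big|+J(f(z)-f(w))-J(z-w).$$
The function $H$ is smooth, so (b) applies to it. Apply (a) to the remainder, viewed as a kernel on distinct midpoints. ∎

### 2.4 The lattice field

**Lemma 2.3.** *The Gaussian process $(2\gamma\bar\eta_N)_{N\in\mathbb N}$ has independent increments and variance $\beta^2\log N+O(1)$. For fixed $A$, on the edges of $[-A2^n,A2^n]^2$ we have $\|\operatorname{Cov}(h-S_n)-K_n\|_*\le C$.*

*Proof.* We have $\operatorname{Cov}(\eta_x,\eta_y)=\mathfrak a(x)+\mathfrak a(y)-\mathfrak a(x-y)$. Here the potential kernel $\mathfrak a$ is harmonic off $0$ and satisfies $\mathfrak a(x)=\frac2\pi\log|x|+\text{const}+O(|x|^{-2})$; see [LL, Chapter 4].

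Let $\mathfrak a_N(x)$ be the average of $\mathfrak a(x-\cdot)$ under the exit distribution defining $\bar\eta_N$. It is harmonic in $B(N)$, and it equals $\mathfrak a(x)$ outside $B(N)$ by optional stopping. By the maximum principle, $\mathfrak a_N=\frac2\pi\log N+O(1)$ on $[-AN,AN]^2$.

Now $\operatorname{Cov}(\eta_x,\bar\eta_N)=\mathfrak a(x)+\mathfrak a_N(0)-\mathfrak a_N(x)$. Hence $\operatorname{Cov}(\bar\eta_M,\bar\eta_N)=\mathfrak a_N(0)$ for $M\ge N$. Since $8\gamma^2/\pi=\beta^2$, this proves the first claim. It also gives
$$\operatorname{Cov}(\eta_x-\bar\eta_N,\eta_y-\bar\eta_N)=\mathfrak a_N(x)+\mathfrak a_N(y)-\mathfrak a_N(0)-\mathfrak a(x-y).$$
Sum over the endpoints of edges $b,b'$ and expand about the midpoints. The first-order terms cancel, so for $N=2^n$,
$$\operatorname{Cov}(h_b-S_n,h_{b'}-S_n)=\beta^2\log\frac N{|b-b'|\vee1}+d(b)+d(b')+O\big((1+|b-b'|)^{-2}\big)$$
with $|d|\le C$. The kernel $d(b)+d(b')=\langle(d(b),1),(1,d(b'))\rangle$ has bounded norm. Compare with (2.2), using (a) and (b). ∎

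## 3. Tightness for the reference field

Let $\mathcal H_n$ be the family of lattice paths in $[0,3N]\times[0,N]$ joining the two short sides. Put $Y_n=\log\mathcal L_{\phi_n}(\mathcal H_n)$.

**Proposition 3.1.** *For every $p>0$, $\sup_n\mathbb Ee^{pY_n}<\infty$.*

### 3.1 Gluing

A *copy* of $\mathcal H_n$ is its image in the primal or dual lattice under a translation and possibly a quarter turn. For each copy, $\log\mathcal L_{\pm\phi_n}$ has the law of $Y_n$.

To a lattice square of side $N$ attach the two copies whose middle third is that square, and choose a path in each. A horizontal and a vertical crossing of one square must meet. Hence along any chain of side-adjacent squares the chosen paths form a connected set. Along a straight row of squares they contain a lengthwise crossing of the row.

Let $\mathcal O(x;r,r')$ be the family of circuits of $x+\mathbb Z^2$ that surround $x$ and lie in $\{r\le|y-x|_\infty\le r'\}$. Lengthwise crossings of the four sides of this annulus contain such a circuit.

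Call a family *standard at scale $n$* if its diameter is at most a fixed multiple of $N$ and it is one of the following:

* the horizontal, or the vertical, crossings of a rectangle with both sides at least $N$;
* $\mathcal O(x;r,r')$ with $r'-r\ge N$.

By the series rule, every standard family satisfies
$$\mathcal L_g(\Gamma)\le C\max_{i\le C}\mathcal L_g(\mathcal H^i)\tag{3.1}$$
for suitable copies $\mathcal H^i$ of $\mathcal H_n$.

### 3.2 The torus and an RSW estimate

On the torus of side $64N$, define $\xi_1,\dots,\xi_n$ by periodizing the covariances. On any square of side $32N$ these fields have their planar law.

Orient edges rightwards and upwards. Let $\omega_b=1/(64N)$ on horizontal edges and $\omega_b=0$ on vertical ones. Define
$$\mathcal C(g)=\min_v\sum_be^{g_b}(\omega_b+\nabla_bv)^2,\qquad F_n=\log\mathcal C(\phi_n),$$
where $v$ ranges over functions on the discrete torus. Note that $|\log\mathcal C(g)|\le\max|g|$.

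Classical planar duality gives
$$\mathbb EF_n\ge0.\tag{3.2}$$
Indeed, let $b^*$ be $b$ turned by a quarter turn about its midpoint, and put $\mathcal C^*(g)=\min_{v^*}\sum_be^{-g_b}(\omega_b+\nabla_{b^*}v^*)^2$. The edge functions $\omega_b$, $\nabla_bv$ and $\nabla_{b^*}v^*$ are mutually orthogonal, and $\sum_b\omega_b^2=1$. Cauchy–Schwarz gives $\mathcal C\mathcal C^*\ge1$. By the symmetries of $\phi_n$, the variables $\mathcal C^*(\phi_n)$ and $\mathcal C(\phi_n)$ have the same law, and (3.2) follows.

**Lemma 3.2.** *There are $M,n_0,C$ such that, for $n\ge n_0$ and $t\ge0$,*
$$\mathbb P(Y_n>2t)\le\mathbb P(F_n<\log M-t)^{1/M}+Ce^{-t}.$$

*Proof.* **Step 1: finitely many conformal maps.** Let $z,w\in[0,3]^2\subset\mathbb C$ with $|z-w|\ge1$. Their *lens* is the set of points within distance $|z-w|$ of both. Put $z'=z-\varepsilon(w-z)$, $w'=w+\varepsilon(w-z)$ and
$$f(\zeta)=\frac i2+\frac1{4\pi}\operatorname{Log}\frac{\zeta-z'}{w'-\zeta}.$$
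This map is injective and holomorphic off the two outward rays from $z'$ and $w'$ along the line through $z,w$. These rays miss the lens. Also $\frac14<\operatorname{Im}f<\frac34$. For a small fixed $\varepsilon$ we have $\operatorname{Re}f(z)<-1$ and $\operatorname{Re}f(w)>4$.

Let $K$ be a compact neighbourhood of the lens in the domain of $f$. For all pairs near $(z,w)$, the lens still lies in $K$ and the two inequalities still hold. By compactness, finitely many pairs $(f_i,K^i)$ serve all $(z,w)$.

Let $\Gamma^i$ be the family of lattice paths in $N(K^i\cap[0,3]^2)$ whose endpoints $Nz,Nw$ satisfy $\operatorname{Re}f_i(z)<-1$ and $\operatorname{Re}f_i(w)>4$. Discard empty families. Every path in $[0,3N]^2$ of diameter at least $N$ contains a member of some $\Gamma^i$, namely the subpath between two points realizing its diameter.

**Step 2: one of the families is short.** Let $\Gamma$ be the family of torus paths crossing the cylinder $\{0\le x_1\le N\}$. Then $\mathcal C(g)\le1/\mathcal L_g(\Gamma)$. To see this, take $\rho$ with $\ell_\rho(\Gamma)=1$. In the cylinder let $u$ be the $\rho$-distance from $\{x_1=0\}$, truncated at $1$, and put $u=1$ for $N\le x_1\le64N$. Then $|\nabla u|\le\rho$, and $v=u-x_1/(64N)$ is periodic.

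Stop a path of $\Gamma$ when it first reaches $\ell^\infty$-distance $N$ from its start. The stopped path lies in one of $64$ vertical translates of $[0,3N]^2$. By the parallel rule, $\mathcal C(\phi_n)$ is at most the sum of $1/\mathcal L_{\phi_n}$ over at most $M$ translates of the families $\Gamma^i$, where $M$ is an absolute constant.

Decreasing events of a Gaussian vector with nonnegative covariances are positively correlated [Pi]. Hence, for some $i$,
$$\mathbb P(\mathcal L_{\phi_n}(\Gamma^i)>e^t)^M\le\mathbb P(F_n<\log M-t).\tag{3.3}$$

**Step 3: transport by $f_i$.** For an edge $b\subset NK^i$, let $E_b$ be the set of edges in the square of side $C_0$ centered at $Nf_i(b/N)$. Choose the constant $C_0$ so large that these sets overlap for adjacent edges. Then $1\le|E_b|\le C$, and each edge lies in at most $C$ of the sets $E_b$. For large $n$ and $P\in\Gamma^i$, the set $\bigcup_{b\in P}E_b$ contains a member of $\mathcal H_n$.

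On the index set $\{(b,b'):b'\in E_b\}$ define
$$g_{(b,b')}=\phi_n(b),\qquad g'_{(b,b')}=\phi_n(b'),\qquad\hat\Gamma=\big\{\{(b,b'):b\in P\}:P\in\Gamma^i\big\},$$
using the planar field. The second formula in (2.1) gives $\mathcal L_g(\hat\Gamma)\le C\mathcal L_{\phi_n}(\Gamma^i)$. The first, with $\hat\rho_{(b,b')}=\rho_{b'}$, gives $\mathcal L_{\phi_n}(\mathcal H_n)\le C\mathcal L_{g'}(\hat\Gamma)$.

Lemmas 2.1 and 2.2 and Markov's inequality now yield
$$\mathbb P(Y_n>2t)\le\mathbb P(\mathcal L_{\phi_n}(\Gamma^i)>e^t)+Ce^{-t}.$$
Combine this with (3.3). ∎

### 3.3 The variance bound

**Lemma 3.3.** *There are $\varepsilon_0>0$ and $C$ with the following property. If $q\ge1$ and $\mathbb P(Y_k>q)\le\varepsilon_0$ for all $0\le k\le n$, then $\operatorname{Var}F_n\le Cq$.*

*Proof.* Let $v$ be the minimizer for $\mathcal C(\phi_n)$. Its lift $u=v+x_1/(64N)$ is harmonic on $\mathbb Z^2$ for the periodic conductances $c_b=e^{\phi_n(b)}$. The gradient of $\log\mathcal C$ at $\phi_n$ is the probability vector
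$$\mu_b=c_b(\nabla_bu)^2/\mathcal C(\phi_n).$$

**Step 1: hypercontractivity.** Let $g$ be a centered Gaussian vector, $\tilde g$ an independent copy, and $g^t=tg+\sqrt{1-t^2}\,\tilde g$. We use the Gaussian covariance identity and Nelson's hypercontractive inequality (see [Ch]):
$$\operatorname{Var}F(g)=\int_0^1\mathbb E\langle\nabla F(g),(\operatorname{Cov}g)\nabla F(g^t)\rangle\,dt,\qquad\mathbb E[f_1(g)f_2(g^t)]\le\|f_1(g)\|_{1+t}\|f_2(g)\|_{1+t}.$$

For $0\le j<n$, partition the edges of the torus by their midpoints into $4^{j+6}$ half-open squares $Q$ of side $2^{n-j}$. Write $Q\sim Q'$ if their closures meet. The covariance of $\xi_{n-j}$ is bounded, and it vanishes between squares with $Q\not\sim Q'$. Hence
$$\operatorname{Var}F_n\le C\sum_{j<n}I_j,\qquad I_j=\int_0^1\sum_{Q\sim Q'}\mathbb E[\mu(Q)\mu^t(Q')]\,dt,$$
where $\mu^t$ is $\mu$ evaluated at $\phi_n^t$. Since $\mu^t$ has total mass one,
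$$I_j\le9\,\mathbb E\max_Q\mu(Q).\tag{3.4}$$
By translation invariance, $\mathbb E\mu(Q)^{1+t}\le\mathbb E\mu(Q)=4^{-j-6}$. So for $j\ge1$,
$$I_j\le9\int_0^14^{-(j+6)\frac{1-t}{1+t}}\,dt\le C/j.\tag{3.5}$$

**Step 2: hole filling.** Fix a vertex $x$, and let $\mathcal E(r)$ be the energy of $u$ on the edges of $x+[-r,r]^2$. For $r=2^k$ put
$$\mathcal O=\mathcal O(x;4r,5r),\qquad\mathcal O^*=\mathcal O(x+(\tfrac12,\tfrac12);2r,3r),\qquad\Lambda_k(g)=\big(\mathcal L_g(\mathcal O)\mathcal L_{-g}(\mathcal O^*)\big)^{1/2}.$$
Take $P\in\mathcal O$ and $P^*\in\mathcal O^*$. The set $D$ of vertices enclosed by $P^*$ contains $x+B(r)$ and is enclosed by $P$. Let $u_0$ be a value of $u$ on $P$. Summation by parts and the maximum principle give
$$\mathcal E(r)\le\sum_{y\in D,\ z\notin D}c_{yz}(u(z)-u(y))(u(y)-u_0)\le\Big(\sum_{b\in P^*}c_b|\nabla_bu|\Big)\Big(\sum_{b\in P}|\nabla_bu|\Big).$$
Minimize over $P,P^*$ and use (2.1). All edges involved are counted in $\mathcal E(8r)$ but not in $\mathcal E(r)$. So $\mathcal E(r)\le\Lambda_k(\phi_n)(\mathcal E(8r)-\mathcal E(r))$, that is,
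$$\mathcal E(r)\le\big(1+1/\Lambda_k(\phi_n)\big)^{-1}\mathcal E(8r).\tag{3.6}$$

**Step 3: many good scales.** Fix $1\le j<n$. Consider the scales $k=n-j,n-j+3,\dots$ that are at most $n$. Their number $m$ is at least $j/3$. We have
$$\Lambda_k(\phi_n)\le\Lambda_k(\phi_k)e^{o_k/2},$$
where $o_k$ is the oscillation of $\phi_n-\phi_k$ on $x+[-2^{k+3},2^{k+3}]^2$.

The variables $\Lambda_k(\phi_k)$ at these scales are independent. Indeed, if $k'\ge k+3$, the annuli at scales $k$ and $k'$ are more than $2^k$ apart, and the cross-covariance of $\phi_k$ and $\phi_{k'}$ is $K_k$.

By (3.1) and the hypothesis, $\mathbb P(\Lambda_k(\phi_k)>C_1e^q)\le C_1\varepsilon_0$ with $C_1$ absolute. The probability that this happens at $m/4$ or more of the scales is at most $2^m(C_1\varepsilon_0)^{m/4}$. We fix $\varepsilon_0$ so small that this is at most $8^{-3m}\le8^{-j}$.

Next, $o_k\le C\sum_{i=k+1}^n2^{k-i}\zeta_i$, where $\zeta_i$ is the supremum of $2^i|\nabla\xi_i|$ over $x+[-2^{i+3},2^{i+3}]^2$. The $\zeta_i$ are i.i.d. with Gaussian tails. So for a large constant $C_2$,
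$$\sum_ko_k\le C\sum_{i=n-j+1}^n\zeta_i\le C_2j$$
outside an event of probability $8^{-j}$. In that case at most $m/4$ of the scales have $o_k>12C_2$.

Thus, with probability at least $1-2\cdot8^{-j}$, at least $j/6$ of the scales have $\Lambda_k(\phi_n)\le Ce^q$. Iterating (3.6) and using $\mathcal E(8N)\le\mathcal C(\phi_n)$, we get
$$\mathcal E(2^{n-j})\le\exp(-cje^{-q})\,\mathcal C(\phi_n).$$
Apply this with $x$ a corner of each square $Q$. A union bound gives
$$\mathbb E\max_Q\mu(Q)\le\exp(-cje^{-q})+C2^{-j}.\tag{3.7}$$

**Step 4: summation.** Use (3.5) for $j\le e^{2q}$, and use (3.4) and (3.7) for larger $j$:
$$\operatorname{Var}F_n\le C+C\sum_{1\le j\le e^{2q}}\frac1j+C\sum_{j>e^{2q}}\exp(-cje^{-q})\le Cq.\qquad∎$$

### 3.4 Proof of Proposition 3.1

**Tightness.** Let $q_n$ be the least $q\ge1$ such that $\mathbb P(Y_k>q)\le\varepsilon_0$ for all $k\le n$. Combine Lemmas 3.2 and 3.3 with (3.2) and Chebyshev's inequality. For $n_0\le k\le n$ and $t>\log M$ we get
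$$\mathbb P(Y_k>2t)\le\Big(\frac{Cq_n}{(t-\log M)^2}\Big)^{1/M}+Ce^{-t}.\tag{3.8}$$
The right side is at most $\varepsilon_0$ when $t=C'\sqrt{q_n}$ with $C'$ a large constant. Hence $q_n\le\max\{q_{n_0},2C'\sqrt{q_n}\}$, so $\sup_nq_n<\infty$. Now (3.8) shows that $\sup_n\mathbb P(Y_n>q)\to0$ as $q\to\infty$.

**Tails.** Let $2\le j\le n$ and $k=n-j$. Tile $[0,3N]\times[0,N]$ by squares of side $2^k$, and discard the top and bottom rows. Call a square good if both attached copies of $\mathcal H_k$ have $\mathcal L_{\phi_k}\le e^q$. This is a site percolation with bounded range of dependence. Its density is as close to $1$ as we wish if the constant $q$ is large.

If no chain of good squares joins the left and right ends, then a $*$-connected chain of at least $2^j-2$ bad squares joins top and bottom. By the usual Peierls count, this has probability at most $e^{-2^j}$ for large fixed $q$. If there is a good chain, the series rule gives $\mathcal L_{\phi_k}(\mathcal H_n)\le(6\cdot4^j)^2e^q$. With (2.3) we obtain
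$$\mathbb P(Y_n>Cj^{3/2}+s)\le e^{-2^j}+e^{-cs^2/j}.$$
This also holds for $j>n$, because a single straight path gives $Y_n\le\log(3N)+\sup_{[0,3N]^2}|\phi_n|$.

Take $j=\lceil2\log_2s\rceil$. Then $\mathbb P(Y_n>2s)\le2e^{-cs^2/\log s}$ for large $s$, uniformly in $n$. ∎

## 4. Resistances and volumes for the lattice field

### 4.1 Proof of (1.1)

Combine Proposition 3.1, (3.1), and Lemmas 2.1 and 2.3. For every standard family $\Gamma$ at scale $n$ lying within distance $C2^n$ of the origin,
$$\mathbb E\big[(e^{S_n}\mathcal L_h(\Gamma))^p\big]+\mathbb E\big[(e^{-S_n}\mathcal L_{-h}(\Gamma))^p\big]\le C_p\qquad(p>0).\tag{4.1}$$

Now let $N$ be any integer with $2^n<N\le2^{n+1}$; the case $N=1$ is trivial. Let $u$ be the unit voltage for $R_N$, so that its energy is $1/R_N$.

Taking $\rho=|\nabla u|$ in (2.1) gives $R_N\le\mathcal L_h(\Gamma)$ for any family $\Gamma$ of paths joining the terminals. Taking $\rho=e^h|\nabla u|$ gives $1/R_N\le\mathcal L_{-h}(\Gamma^*)$ for any family $\Gamma^*$ of edge sets separating them, since a current $1/R_N$ crosses each such set. We choose these families as follows.

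* For the annulus, $\Gamma$ consists of the horizontal crossings of $[N,2N+1]\times[0,N]$, and $\Gamma^*=\mathcal O((\frac12,\frac12);N+1,2N)$.
* For the square, $\Gamma$ consists of its horizontal crossings, and $\Gamma^*$ of the vertical dual crossings of $[-N+\frac12,N-\frac12]\times[-N-\frac12,N+\frac12]$.

All four families are standard. The Gaussian variable $2\gamma\bar\eta_N-S_n$ has bounded variance, so (4.1) and Cauchy–Schwarz give (1.1). ∎

### 4.2 Volumes

We quote the following facts on Gaussian multiplicative chaos. Let $G_t$ be the centered Gaussian field with covariance $\int_1^{e^t}\kappa(u(x-y))\,du/u$, and put $M_t=\int_{[0,1]^2}e^{\beta G_t-\beta^2t/2}dx$. As $t\to\infty$, each of the following converges in law to a variable with values in $(0,\infty)$:

* $M_t$, if $\beta<2$ [Ka];
* $t^{1/2}M_t$, if $\beta=2$ [DRSV1, DRSV2];
* $t^{3\beta/4}e^{(\beta-2)^2t/2}M_t$, if $\beta>2$ [MRV].

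The variable $Z_n=\int_{[0,N]^2}e^{\phi_n}dx$ has the law of $N^{2+\beta^2/2}M_{\log N}$. So in all three cases
$$\log(Z_n/\Theta_n)\text{ is tight.}\tag{4.2}$$

We also use a standard consequence of Kahane's convexity inequality [Ka]. If two centered Gaussian fields $g,g'$ have bounded covariances that differ pointwise by at most $A$, then $\mathbb E(\int e^g)^p\le C(A,p)\,\mathbb E(\int e^{g'})^p$ for every real $p$.

**Lemma 4.1.** *There is $p_0\in(2/\psi,1)$ such that $\sup_n\mathbb E[(e^{-S_n}V_n/\Theta_n)^p]<\infty$ for $p=-1$ and for $p=p_0$.*

*Proof.* Divide $[0,N]^2$ into $(2N+1)^2$ equal squares, indexed in the natural order by $x\in B_n$. Divide each into four quarters, indexed by the edges at $x$. This defines a map $z\mapsto b(z)$ with $V_n\asymp\int_{[0,N]^2}e^{h_{b(z)}}dz$. By Lemma 2.3 and (2.2), the covariance of $h_{b(z)}-S_n$ is $K_n+O(1)$. By Kahane's inequality it suffices to bound the moments of $Z_n/\Theta_n$.

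The square $[0,2^{k+j}]^2$ contains $4^{j-1}$ squares $Q$ of side $2^k$ at mutual distance at least $2^k$. The masses $Z(Q)=\int_Qe^{\phi_k}$ are independent copies of $Z_k$.

*Negative moment.* By (4.2), choose $c$ with $\mathbb P(Z_k<c\Theta_k)\le\frac12$ for all $k$. Taking $k=n-j$ and using (2.3),
$$\mathbb P\big(\log(Z_n/\Theta_n)<-Cj^{3/2}-s\big)\le2^{-4^{j-1}}+e^{-cs^2/j}.$$
For $j>n$ this follows directly from (2.3) with $k=0$. The choice $j=\lceil2\log_2s\rceil$ bounds all negative moments.

*Positive moment.* We claim that there is $j_0$ such that, for $j\ge j_0$, $x>0$ and $y\ge0$,
$$\mathbb P(Z_{k+j}\ge xe^y)\ge ce^{-Cy^2/j}\min\{1,4^j\,\mathbb P(Z_k\ge x)\}.\tag{4.3}$$
The probability that some $Q$ has $Z(Q)\ge x$ is at least a constant times the minimum above. Condition on $\phi_k$, choose such a $Q$, and let $\nu$ be the probability measure $e^{\phi_k}dz/Z(Q)$ on $Q$. By Jensen's inequality,
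$$Z_{k+j}\ge x\exp\int(\phi_{k+j}-\phi_k)\,d\nu.$$
The integral is conditionally a centered Gaussian. Its variance is at least $cj$, because the covariance of $\phi_{k+j}-\phi_k$ is at least $cj$ throughout $Q\times Q$. This proves (4.3).

Suppose that $\mathbb P(Z_k\ge x)\ge4^{-j}$. Apply (4.3) with $y=\varepsilon j$. Then apply it again, from scale $k+j$, with $y=0$ and $i=j_0+\lceil C\varepsilon^2j\rceil$ further scales. This gives $\mathbb P(Z_{k+j+i}\ge xe^{\varepsilon j})\ge c'$.

By (4.2) it follows that $xe^{\varepsilon j}\le C2^{\psi(j+i)}\Theta_k$. For small fixed $\varepsilon$ this says that $x\le C2^{\psi'j}\Theta_k$ with $\psi'<\psi$. Hence $\mathbb P(Z_k\ge2C2^{\psi'j}\Theta_k)<4^{-j}$ for all $k$ and all $j\ge j_0$. So the moments of order $0<p<2/\psi'$ are bounded. Since $\psi>2$, a suitable $p_0$ exists. ∎

### 4.3 A Poincaré inequality

From now on $\mathcal E(f)=\sum_be^{h_b}(\nabla_bf)^2$, and $\|\cdot\|$ is the norm of $\ell^2(\pi_\eta)$. Put $\mathcal E_T(f)=\mathcal E(f)+\|f\|^2/T$.

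For $x\in\mathbb Z^2$, $k\ge1$ and $r=2^k$, let $\mathcal G(x,k)$ consist of all unions of a circuit in $\mathcal O(x;r,2r)$ with a horizontal crossing of $x+[0,8r]\times[0,r]$. Let $\mathcal G(x,0)$ have a single member, the set of all edges of $x+B(8)$. Put $L(x,k)=\mathcal L_h(\mathcal G(x,k))$ and $L_k=L(0,k)$. These families have three properties.

1. Members are connected. If $|x-x'|_\infty\le2^k$, every member of $\mathcal G(x,k)$ meets every member of $\mathcal G(x',k+1)$, since it crosses the annulus of the latter.
2. For every $f$, some member of $\mathcal G(x,k)$ has $\sum|\nabla f|\le(L(x,k)\mathcal E(f))^{1/2}$, by (2.1).
3. All positive moments of $e^{S_k}L_k$ are bounded in $k$, by (4.1) and the series rule.

For $y\in B_n$, obtain $y_k$ by rounding each coordinate of $y$ towards zero to a multiple of $2^k$. Then $y_0=y$, $y_{n+1}=0$ and $|y_k-y_{k+1}|_\infty\le2^k$. Define
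$$\mathcal R_n(y)=\Big(\sum_{k=0}^{n+1}L(y_k,k)^{1/2}\Big)^2,\qquad U_n=\sum_{y\in B_n}\pi_\eta(y)\mathcal R_n(y).$$
Any members of $\mathcal G(y_k,k)$, $0\le k\le n+1$, connect $y$ to a circuit around $0$ in $B_{n+2}\setminus B_n$. Therefore
$$f(y)^2\le\mathcal R_n(y)\,\mathcal E(f)\tag{4.4}$$
whenever $f$ vanishes outside $B_n$, or vanishes on a path from $0$ to $B_{n+2}^c$.

**Lemma 4.2.** *If $f\ge0$ everywhere and $f\ge m\ge0$ on a path from $0$ to $B_{n+2}^c$, then*
$$m^2V_n\le(U_n+T)\,\mathcal E_T(f).$$
*Moreover, $\sup_n\mathbb E[(U_n/\Theta_n)^p]<\infty$ for some $p>0$.*

*Proof.* Write $m\le(m-f)_++f$ and apply (4.4) to $(m-f)_+$. This gives $m\sqrt{V_n}\le\sqrt{U_n\mathcal E(f)}+\|f\|$. The first claim follows by Cauchy–Schwarz.

Again by Cauchy–Schwarz,
$$U_n\le2\sum_{k=0}^{n+1}(n+2-k)^2\sum_{x\in2^k\mathbb Z^2\cap B_n}L(x,k)\,\pi_\eta(x+B_k).$$
The product $L(x,k)\pi_\eta(x+B_k)$ is unchanged when a constant is added to $\eta$. Since $\eta$ has stationary increments, this product has the law of $L_kV_k$.

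Fix $p\in(2/\psi,p_0)$. Lemma 4.1, property 3 and Hölder's inequality give $\mathbb E(L_kV_k)^p\le C\Theta_k^p$. Also $\Theta_k\le C(n+2-k)^a2^{-\psi(n-k)}\Theta_n$. Since $p<1$ and $p\psi>2$,
$$\mathbb EU_n^p\le C\Theta_n^p\sum_{k=0}^{n+1}(n+2-k)^{(2+a)p}\,2^{(2-p\psi)(n-k)}\le C\Theta_n^p.\qquad∎$$

Put $\mathrm{Cap}_n=1/R_{\rm eff}(B_n,B_{n+1}^c)$. Let $\chi_n$ be the least nonnegative number such that
$$L_n\le e^{\chi_n-S_n},\qquad\mathrm{Cap}_n\le e^{\chi_n+S_n},\qquad U_n\le e^{\chi_n}\Theta_n,\qquad e^{-\chi_n}\le\frac{V_n}{e^{S_n}\Theta_n}\le e^{\chi_n}.$$
The results of this section show that
$$\mathbb P(\chi_n>s)\le Ce^{-cs}\quad\text{uniformly in }n.\tag{4.5}$$

## 5. The random walk

Write $p_t(x,y)=P_\eta^x(X_t=y)/\pi_\eta(y)$. Let $P$ be the transition operator, and put $\alpha=T/(T+1)$. The form $\mathcal E_T$ is that of the operator $\alpha^{-1}-P$ on $\ell^2(\pi_\eta)$. Define
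$$\Delta_n=\max_{0\le k\le n+2}\big(\chi_k+|S_k-S_n|-|n-k|/10\big)\ge0.$$
By (4.5), Lemma 2.3 and a union bound, $\mathbb P(\Delta_n>s)\le Ce^{-cs}$ uniformly in $n$.

### 5.1 Upper bound on the heat kernel

**Lemma 5.1.** *If $\Theta_{n-1}<T\le\Theta_n$, then $Tp_{2T}(0,0)\le Ce^{5\Delta_n-S_n}$.*

*Proof.* Let $u=\sum_{t\ge0}\alpha^{t+1}p_t(0,\cdot)$. Then $u>0$, $\sum_y\pi_\eta(y)u(y)=T$, and $\mathcal E_T(u,f)=f(0)$ for all $f\in\ell^2(\pi_\eta)$. Since $p_{2t}(0,0)$ is nonincreasing in $t$,
$$\|u\|^2=\sum_{t\ge0}(t+1)\alpha^{t+2}p_t(0,0)\ge cT^2p_{2T}(0,0).\tag{5.1}$$

We use two facts about each level $m>0$. First,
$$\mathcal E_T(u\wedge m)\le\mathcal E_T(u,u\wedge m)\le m.$$
Second, every connected component $D$ of $\{u\ge m\}$ contains $0$. Indeed, $\pi_\eta(D)\le T/m$, so $1_D\in\ell^2(\pi_\eta)$, and $1_D(0)=\mathcal E_T(u,1_D)>0$. Thus each vertex $y$ is joined to $0$ by a path on which $u\ge u(y)$.

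For $y\notin B_{n+2}$, apply Lemma 4.2 to $u\wedge m$ with $m=u(y)$. It gives
$$u(y)\le m_*:=(U_n+T)/V_n\le2e^{2\Delta_n-S_n}.$$

Partition $B_{n+2}$ into $A_0=B_2$ and $A_k=B_{k+2}\setminus B_{k+1}$, $1\le k\le n$. Let $y\in A_k$ and $m=u(y)$. Any union of members of $\mathcal G(0,k),\dots,\mathcal G(0,n)$ is connected and leaves $B_{n+2}$. It also contains a vertex where $u\ge m$: for $k=0$ it contains $y$, and for $k\ge1$ it contains a circuit separating $0$ from $y$. Property 2, applied to $u\wedge m$, gives
$$(m-m_*)_+^2\le m\bar L_k,\qquad\bar L_k:=\Big(\sum_{i=k}^nL_i^{1/2}\Big)^2.$$
Hence $u\le2m_*+\bar L_k$ on $A_k$.

By the definition of $\Delta_n$, with $j=n-k$,
$$\bar L_k\le(j+1)^2e^{\Delta_n+j/10-S_n},\qquad V_{k+2}\le C4^{-j}\Theta_ne^{\Delta_n+j/10+S_n}.$$
Since $e^{3/10}<4$, we obtain
$$\|u\|^2\le m_*T+\sum_{k=0}^n(2m_*+\bar L_k)^2V_{k+2}\le C\Theta_ne^{5\Delta_n-S_n}.$$
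Combine this with (5.1) and $\Theta_n\le2^\psi T$. ∎

### 5.2 Confinement

**Lemma 5.2.** *Let $n\ge0$ and let $s$ be an integer larger than a suitable constant. With $\mathbb P$-probability at least $1-Ce^{-cs}$,*
$$P^0_\eta\big(X\text{ leaves }B_{n+s^3+1}\text{ by time }\Theta_n\big)\le4e^{-s}.$$

*Proof.* Put $T=\lfloor\Theta_n\rfloor$. Let $j\ge n$ and $k\ge j+3$. Let $\tau$ be the exit time from $B_{k+1}$, and put $w(x)=E^x_\eta\alpha^\tau\in(0,1]$.

In $B_{k+1}$ we have $Pw=w/\alpha>w$, so every vertex there has a neighbour with larger $w$. Hence $w\ge w(0)$ along some path from $0$ to $B_{k+1}^c$.

Let $\zeta$ be the voltage equal to $1$ on $B_k$ and $0$ off $B_{k+1}$. Then $\mathcal E_T(w,\zeta^2w)=0$, the sums being finite. Expanding the square on each edge gives
$$\mathcal E_T(\zeta w)=\mathcal E_T(w,\zeta^2w)+\sum_{b=xy}e^{h_b}w(x)w(y)(\nabla_b\zeta)^2\le\mathrm{Cap}_k.$$
Since $k\ge j+3$, we have $\zeta w\ge w(0)$ on a path from $0$ to $B_{j+2}^c$. Lemma 4.2 at scale $j$ gives
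$$w(0)^2\le\frac{(U_j+T)\,\mathrm{Cap}_k}{V_j}\le2e^{2\chi_j+\chi_k+S_k-S_j}.\tag{5.2}$$

Now put $j_i=n+is^2$ for $0\le i\le s$. By Lemma 2.3 the $s$ increments $S_{j_{i+1}}-S_{j_i}$ are independent, and each is at most $-5s$ with probability at least $c$. So with probability at least $1-Ce^{-cs}$, some increment is at most $-5s$ and all $\chi_{j_i}$ are at most $s$.

For the corresponding pair $(j,k)$, (5.2) gives $w(0)\le\sqrt2e^{-s}$. Finally, $P^0_\eta(\tau\le T)\le\alpha^{-T}w(0)\le e\,w(0)\le4e^{-s}$. ∎

### 5.3 Proof of Theorem 1

Let $\Theta_{n-1}<T\le\Theta_n$, so that $N_T=2^n$. Then
$$D_T=\log(Tp_{2T}(0,0))+S_n+\log\pi_\eta(0),$$
and $\log\pi_\eta(0)$ has Gaussian tails. Lemma 5.1 bounds $D_T$ from above.

For the lower bound put $m=n+s^3+1$. On the event of Lemma 5.2, reversibility and Cauchy–Schwarz give
$$p_{2T}(0,0)=\sum_y\frac{P^0_\eta(X_T=y)^2}{\pi_\eta(y)}\ge\frac{P^0_\eta(X_T\in B_m)^2}{V_m}\ge\frac1{4V_m}.\tag{5.3}$$
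With probability at least $1-Ce^{-cs}$ we have $\chi_m\le s$ and $S_m-S_n\le s^3$. In that case $V_m\le Te^{S_n+Cs^3}$.

None of these events depends on $T$ within the given range. Hence
$$\mathbb P\Big(\max_{\Theta_{n-1}<T\le\Theta_n}|D_T|>Cs^3\Big)\le Ce^{-cs}.$$
This proves the tail bound. Taking $s$ to be a large multiple of $\log n$, Borel–Cantelli gives $D_T=O((\log\log T)^3)$ almost surely.

By Lemma 2.3, on an extended space there is a Brownian motion with $-S_n=W(v_n)$, where $v_n=\operatorname{Var}S_n=\beta^2n\log2+O(1)$. When $N_T=2^n$ we have $v_n=\sigma^2\log T+O(\log\log T)$. Almost surely, $W$ oscillates by $O(\log t)$ on intervals of length $O(\log t)$ around time $t$. This gives the Brownian approximation. The two limit laws follow from those for $W$. ∎

### 5.4 Proof of Theorem 2

Let $N_T=2^n$. Lemma 5.2, with $s$ large and fixed, gives the upper bound on $\max_{t\le T}|X_t|$.

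For the lower bound, use Lemma 5.1 and the Cauchy–Schwarz step in (5.3). For $0\le j\le n$,
$$P^0_\eta(X_T\in B_{n-j})^2\le p_{2T}(0,0)V_{n-j}\le Ce^{6\Delta_n}3^{-j}.$$
Since $\Delta_n$ is tight, it suffices to take $j$ large and fixed.

For exit times, monotonicity reduces the claim to $N=2^n$. Let $\mathsf g$ be the Green density, relative to $\pi_\eta$, of the walk killed outside $B_n$. By (4.4),
$$\mathsf g(0,y)\le\mathsf g(y,y)=R_{\rm eff}(y,B_n^c)\le\mathcal R_n(y).$$
Summing against $\pi_\eta$ gives $E^0_\eta\tau_N\le U_n\le e^{\chi_n}\Theta_n$.

If $n>s^3$, Lemma 5.2 at scale $n-s^3-1$ gives $E^0_\eta\tau_N\ge\frac12\,2^{-\psi(s^3+1)}\Theta_n$ with probability at least $1-Ce^{-cs}$. If $n\le s^3$, the same bound follows from $\tau_N\ge1$. ∎

### 5.5 Proof of (1.2)

Let $2^n\le N<2^{n+1}$. Rayleigh monotonicity and properties 1 and 2 of Section 4.3 give
$$\max_{k<n}\frac1{\mathrm{Cap}_k}\le R_{\rm eff}(0,B(N)^c)\le\Big(\sum_{k\le n}L_k^{1/2}\Big)^2.$$
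By Borel–Cantelli, both $\max_{k\le n}\chi_k$ and $|S_n-S_{n-1}|$ are almost surely $O(\log n)$. So
$$\log R_{\rm eff}(0,B(N)^c)=\max_{k\le n}W(v_k)+O(\log n).$$
The times $v_k$ have bounded gaps, and $v_n=4\theta^2\log N+O(1)$. This gives (1.2) and completes the proof of Theorem 3. ∎

**Remark.** Hirsch's law [Hi] gives $\liminf_{t\to\infty}(t/\log\log t)^{-1/2}\max_{s\le t}W(s)=0$ almost surely. By (1.2), the lower limit of $\log R_{\rm eff}(0,B(N)^c)/(\log N/\log\log\log N)^{1/2}$ is therefore $0$. Theorem 1.4 in the arXiv version of [BDG] states that it is positive. The argument there invokes Chung's law, which concerns $\max|W|$ rather than $\max W$. No result of [BDG] is used in our proofs.
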